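\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On front formation for the semigeostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The semigeostrophic equations describe a rapidly rotating fluid whose state at time $t$ is an optimal transport map $\nabla P_t$ onto a moving target. They were introduced to explain atmospheric fronts, which are discontinuities of $\nabla P_t$. Weak solutions exist for all time by a theorem of Benamou and Brenier, while the general theory of smooth solutions is local in time.

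We show that fronts form in finite time from smooth data, with finite energy and no forcing. In every smooth bounded convex domain of dimension two or three, this happens for some real-analytic data with constant potential vorticity and arbitrarily weak wind. In particular, global smooth solutions need not exist. The reason is that the flow bends the boundary of the target further than the monotonicity of a continuous optimal map allows.

We end with a periodic slab, which has no side walls, and construct smooth data that produce a front of positive area just above the ground. This gives finite-time breakdown for the surface semigeostrophic equations.
\end{abstract}

\maketitle

\section{Introduction}

The semigeostrophic equations are the standard model for the formation of fronts in the atmosphere. Hoskins and Bretherton \cite{HB} found exact solutions that become singular in finite time. These live on unbounded domains, have infinite energy, and are driven by an imposed background flow. Cullen and Purser \cite{CP} proposed a convexity principle for continuing such solutions, and Benamou and Brenier \cite{BB} used optimal transport to construct global weak solutions; see \cite{CF,ACDF1,ACDF2} and the survey \cite{Fig} for later developments. Smooth solutions are known to exist for a short time on the torus \cite{Loe,CCF}, on smooth planar domains \cite{Sil}, and for small data with constant potential vorticity in a periodic slab \cite{LW}. To our knowledge, it has not been shown in any of these settings that a smooth initial state can break down, or that a front can appear. We prove that both happen in the presence of a boundary.

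Let $\Omega\subset\RR^d$, $d\in\{2,3\}$, be a bounded convex domain with outer unit normal $\n$. Set $Jy=(-y_2,y_1)$ if $d=2$ and $Jy=(-y_2,y_1,0)$ if $d=3$. The unknowns are a velocity $u$ and a function $P_t(x)$, convex in $x$, and the equations are
\begin{equation}\label{SG}
\partial_t\nabla P+(u\cdot\nabla)\nabla P=J(\nabla P-x),\qquad \dv u=0,\qquad u\cdot\n=0\ \text{ on }\partial\Omega.
\end{equation}
The right-hand side is the geostrophic wind, $\det\nabla^2P$ is the potential vorticity, and when $d=3$ the derivative $\partial_3P$ represents temperature. The fluid is at rest when $P=|x|^2/2$. We call $P_0$ a \emph{smooth state} if $P_0\in C^\infty(\overline\Omega)$ and $\nabla^2P_0>0$ on $\overline\Omega$. We are concerned with the following question.

\begin{problem}\label{prob}
Does every smooth state launch a global smooth solution of \eqref{SG}? If not, can $\nabla P_t$ become discontinuous in finite time?
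\end{problem}

Our starting point is a theorem of Chodosh, Jain, Lindsey, Panchev and Rubinstein \cite{CJLPR}. They observed that an optimal map, being monotone, turns tangent vectors by at most $\pi/2$. They deduced that the optimal map from a convex planar domain is discontinuous whenever the boundary of the target has an arc of total curvature less than $-\pi$. (For recent work on the singular set of a fixed transport problem, see \cite{CLLLW,MR}.) In \eqref{SG} the target $\nabla P_t(\Omega)$ moves like a vortex patch, and patches tend to wind into spirals. For the planar Euler equations, winding gives growth of norms in infinite time \cite{Nad,DEJ}. Here a bounded amount of winding already forces a discontinuity.

This leads to a sufficient condition for front formation in the plane, in terms of the energy and the wind speed along the wall. The same method answers Problem \ref{prob} in every smooth bounded convex domain in two and three dimensions. We then treat the periodic slab, where the boundary of the target does not overturn and a second mechanism is needed. Our data are large in $C^2$, and we make no claim about data with small Rossby number. Nor do we treat the torus $\TT^2$. There $\nabla P_t$ stays continuous \cite{Loe,ACDF1}, and our method says nothing about its derivatives.

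Section \ref{sec:wall} contains the results for bounded domains, followed by examples that test their hypotheses. Section \ref{sec:slab} is devoted to the example in the slab, which we call the ``warm streak.'' Appendix \ref{sec:app} collects three auxiliary propositions.

\section{A sufficient condition for front formation}\label{sec:wall}

We first fix the notion of solution. For a Lipschitz convex function $P$ on $\overline\Omega$, let
\[
P^*(y)=\max_{x\in\overline\Omega}\big(\langle x,y\rangle-P(x)\big),\qquad y\in\RR^d.
\]
The set of maximizers is $\partial P^*(y)$. It is a nonempty compact convex subset of $\overline\Omega$, and $\partial P^*$ has closed graph. Let $\Sigma(P)$ be the set of points of $\Omega$ at which $P$ is not differentiable. This is the discontinuity set of $\nabla P$, and we call it the \emph{front}. Two elementary facts will be used throughout.

\medskip
\noindent Property \textbf{A} (monotonicity): If $x\in\partial P^*(y)$ and $\tilde x\in\partial P^*(\tilde y)$, then $\langle x-\tilde x,y-\tilde y\rangle\ge0$.

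\medskip
\noindent Property \textbf{B}: If $y$ is outside the support of $(\nabla P)_\#dx$, then $\partial P^*(y)\cap\Omega\subset\Sigma(P)$.

\medskip
To see the second, suppose that $P$ is differentiable at $x\in\partial P^*(y)\cap\Omega$. Then $y=\nabla P(x)$, and $\nabla P$ is continuous at $x$ on its domain, so $y$ is in the support.

Following \cite{BB}, a \emph{weak solution} on $[0,T]$ with datum $P_0$ is a weakly continuous family of absolutely continuous measures $\rho_t$, supported in a fixed compact set, such that $\rho_0=(\nabla P_0)_\#dx$ and
\begin{equation}\label{dual}
\partial_t\rho_t+\dv\big(\rho_t\,J(y-\nabla P_t^*)\big)=0
\end{equation}
in distributions. Here $P_t$ is the Brenier potential, that is, the convex function with $(\nabla P_t)_\#dx=\rho_t$. Weak solutions exist for all time for every smooth state \cite{BB,CF}. We will not assume that they are unique. We write $\Lambda_t$ for the support of $\rho_t$, and
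\[
E(P)=\frac12\int_\Omega|\nabla P-x|^2\,dx
\]
for the energy.

Every classical solution of \eqref{SG} with $\nabla^2P_t>0$ is a weak solution, as one sees by differentiating $\int_\Omega\varphi(\nabla P_t)\,dx$ in time. Thus, if every weak solution has a nonempty front at time $t$, no classical solution exists on $[0,t]$.

\begin{theorem}\label{criterion}
Let $\Omega\subset\RR^2$ be a bounded convex domain with $C^1$ boundary of length $L$, and let $I\subset\partial\Omega$ be a nonempty open arc. Let $0\le a<b\le M$, and let
\begin{equation}\label{time}
T_2>T_1>\frac{3(L+2\pi a)(L+2\pi b)}{L(b-a)}.
\end{equation}
There is $E_0>0$ with the following property. Suppose that $P_0$ is a smooth state with $E(P_0)\le E_0$ and
\begin{equation}\label{wind}
\sup_{I}|\nabla P_0-x|\le a,\qquad b\le\max_{\overline\Omega}|\nabla P_0-x|\le M.
\end{equation}
Then every weak solution with datum $P_0$ satisfies $\HH^1(\Sigma(P_t))>0$ for all $t\in[T_1,T_2]$.
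\end{theorem}

For well-chosen data the front appears almost at once, and the argument also works in three dimensions.

\begin{theorem}\label{main}
Let $\Omega\subset\RR^d$, $d\in\{2,3\}$, be a bounded convex domain whose boundary is $C^1$ near some point $x_0$ with $J\n(x_0)\ne0$. Let $0<\tau<T$ and $\eps>0$. There is a smooth state $P_0$, real-analytic near $\overline\Omega$, with
\[
\det\nabla^2P_0\equiv1,\qquad |\nabla P_0-x|\le\eps\quad\text{on }\overline\Omega,
\]
such that every weak solution with datum $P_0$ satisfies $\HH^1(\Sigma(P_t))>0$ for all $t\in[\tau,T]$. The same conclusion holds for every smooth state sufficiently close to $P_0$ in $C^1(\overline\Omega)$.
\end{theorem}

The hypothesis on $\Omega$ holds for all convex domains with $C^1$ boundary, and also for boxes and circular cylinders. Neither \eqref{wind} nor the smallness of the energy can be dropped from Theorem \ref{criterion} (Example \ref{ex1}). On the other hand, that theorem applies to data whose initial target is a disk (Example \ref{ex2}).

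In the proof of Theorem \ref{criterion}, the target grows a spiral arm that goes all the way around $\Omega$. This is the configuration excluded in \cite[Theorem 2]{CJLPR}. We cannot quote that theorem, because for a weak solution $\Lambda_t$ is merely a compact set. Lemma \ref{shadow} is a form of their monotonicity argument that needs no regularity of the target.

Both proofs use the following notation. Let $\Pi$ be the nearest point projection onto $\overline\Omega$, and let $\Phi_t$ be the flow of the $1$-Lipschitz vector field
\[
U(y)=J(y-\Pi(y)).
\]
This is the velocity in \eqref{dual} for the fluid at rest. The flow fixes $\overline\Omega$ pointwise, preserves $\dist(\cdot,\Omega)$, and has speed at most $\dist(\cdot,\Omega)$. Limits of compact sets are taken in the Hausdorff distance.

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that no such $E_0$ exists. Then there are weak solutions $P^j$ whose data satisfy \eqref{wind} and $E(P_0^j)\to0$, and times $t_j\in[T_1,T_2]$ with $\HH^1(\Sigma(P^j_{t_j}))=0$. Passing to a subsequence, we may assume that $t_j\to t$ and $\Lambda^j_0\to K_0$. By Proposition \ref{passive}, $\Lambda^j_{t_j}\to\Phi_t(K_0)$, and both $Q_j=P^j_0$ and $Q_j=P^j_{t_j}$ satisfy
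\begin{equation}\label{close}
\sup\big\{|x-\Pi(y)|:\ y\in\RR^d,\ x\in\partial Q_j^*(y)\big\}\longrightarrow0.
\end{equation}
The following lemma, valid for $d\in\{2,3\}$, is the heart of the proof.

\begin{lemma}\label{shadow}
Let $Q_j$ be Lipschitz convex functions on $\overline\Omega$ satisfying \eqref{close}, and suppose that the supports of $(\nabla Q_j)_\#dx$ converge to $K$. Suppose that $\partial\Omega$ is $C^1$ near $\bar x\in\partial\Omega$, and that for some $0<s_0<s_1$,
\[
\bar x+s_0\n(\bar x)\notin K,\qquad \bar x+s_1\n(\bar x)\in K.
\]
Then $\HH^1(\Sigma(Q_j))>0$ for all large $j$.
\end{lemma}

In words, the target of a continuous map cannot overhang empty space. We postpone the proof and first finish that of the theorem.

We begin by locating $K_0$. If $y=\nabla P_0^j(x)$, then $x=\Pi(y)+o(1)$ by \eqref{close}, so $|y-x|=\dist(y,\Omega)+o(1)$. Hence $K_0$ contains a point at distance at least $b$ from $\Omega$. Let $x_*$ be its projection. Since the data have no front, Lemma \ref{shadow} shows that
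\begin{equation}\label{arm}
x_*+s\n(x_*)\in K_0\qquad\text{for }0<s\le b.
\end{equation}

Next fix $x_I\in I$ and write $e=\n(x_I)$. We claim that
\begin{equation}\label{gap}
x_I+se\notin K_0\qquad\text{for }s>a.
\end{equation}
Indeed, suppose that $\nabla P^j_0(x_j)\to x_I+se$ with $s>0$. Then $x_j\to x_I$ by \eqref{close}. Move $x_j$ in the direction $e$ until it reaches a boundary point $\tilde x_j$. Then $\tilde x_j\to x_I$, so $\tilde x_j\in I$ for large $j$. By convexity $\langle\nabla P_0^j(\tilde x_j),e\rangle\ge\langle\nabla P^j_0(x_j),e\rangle$. Therefore $a\ge\langle\nabla P_0^j(\tilde x_j)-\tilde x_j,e\rangle\ge s-o(1)$, which proves \eqref{gap}.

Now we let the flow act. A point at distance $s>0$ from $\Omega$ travels counterclockwise with speed $s$ along the parallel curve, whose length is $L+2\pi s$. Its projection therefore moves monotonically around $\partial\Omega$, periodically in time, with frequency $\nu(s)=s/(L+2\pi s)$. Let $\sigma(s)$ be the length traveled up to time $t$ by the projection of the point starting at $x_*+s\n(x_*)$. Then $\sigma$ is continuous and
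\[
|\sigma(s)-L\nu(s)t|<L.
\]
Condition \eqref{time} gives $(\nu(b)-\nu(a))t>3$. So we can pick $s_0\in(a,b)$ with $(\nu(b)-\nu(s_0))t>3$, and then $\sigma(b)-\sigma(s_0)>L$. It follows that the spiral
\[
\{\Phi_t(x_*+s\n(x_*)):\ s_0<s\le b\}
\]
projects onto all of $\partial\Omega$. By \eqref{arm}, it is contained in $\Phi_t(K_0)$.

By \eqref{gap}, the point $\Phi_t(x_I+s_0e)$ is not in $\Phi_t(K_0)$. It has the form $\bar x+s_0\n(\bar x)$, and the spiral contains a point $\bar x+s_1\n(\bar x)$ with $s_1>s_0$. Lemma \ref{shadow} now gives $\HH^1(\Sigma(P^j_{t_j}))>0$ for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{shadow}]
Set $z_i=\bar x+s_i\n(\bar x)$ for $i=0,1$, and $\ell=s_1-s_0$. Choose a closed ball $B$ centered at $z_0$ and disjoint from $K\cup\overline\Omega$, so small that $\partial\Omega$ is $C^1$ near $\Pi(B)$. Let
\[
C_j=\bigcup_{y\in B}\partial Q_j^*(y).
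\]
For large $j$, Property \textbf{B} gives $C_j\cap\Omega\subset\Sigma(Q_j)$. The set $C_j$ is connected, because $B$ is connected and $\partial Q_j^*$ is upper semicontinuous with connected values. Since $\Pi$ is not constant on $B$, \eqref{close} shows that $C_j$ is not a single point. So if $C_j$ contains a point $x\in\Omega$, it meets every small sphere about $x$, and $\HH^1(C_j\cap\Omega)>0$.

It remains to exclude that $C_j\subset\partial\Omega$ along a subsequence. In that case, for $y\in B$ the convex set $\partial Q_j^*(y)$ lies in a supporting hyperplane of $\Omega$. For large $j$ it also lies in the $C^1$ part of the boundary, so $\n$ takes a single value $N_j(y)$ on it. The map $N_j$ is continuous because $\partial Q_j^*$ has closed graph. By \eqref{close}, $N_j\to N:=\n\circ\Pi$ uniformly on $B$.

Since $z_1\in K$, there are points $x_j\in\Omega$ with $y_j:=\nabla Q_j(x_j)\to z_1$. For $z$ near $z_1$, put $\Psi(z)=z-\ell\,\n(\Pi(z))$. Then $\Psi$ is continuous, $\Psi(z_1)=z_0$, and $y=\Psi(z)$ implies $z=y+\ell N(y)$. For large $j$, the continuous map
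\[
y\longmapsto\Psi\big(y_j+\ell N(y)-\ell N_j(y)\big)
\]
sends $B$ into itself. By Brouwer's theorem it has a fixed point $y$, and this point satisfies
\[
y_j-y=\ell N_j(y).
\]
Take any $x\in\partial Q_j^*(y)$, so that $N_j(y)=\n(x)$. Property \textbf{A} yields
\[
0\le\langle x_j-x,y_j-y\rangle=\ell\,\langle x_j-x,\n(x)\rangle.
\]
The right-hand side is negative, because $x_j$ is an interior point of the convex set $\Omega$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The problem is invariant under translating $x$ and $y$ together, so we may take $x_0=0$. Write $\n_0=\n(0)$. In this proof only, coordinates refer to an orthonormal frame with
\[
e_1=J\n_0/|J\n_0|,\qquad e_2=-\n_0.
\]
Thus $\Omega\subset\{x_2>0\}$. Fix $0<\delta<\eps/2$ so small that, within distance $2\delta T$ of the origin, $\partial\Omega$ is $C^1$ and $\langle J\n,e_1\rangle>0$.

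For small $\lambda>0$ put $c=e^{-\delta/\lambda}$, and consider on $\{x_2>-c\}$ the relations
\begin{equation}\label{finger}
x_1=y_1+\lambda\arctan\frac{y_1}{x_2+c},\qquad
y_2=x_2+\lambda\log\sqrt{y_1^2+(x_2+c)^2}.
\end{equation}
Here $x_1+iy_2$ is a holomorphic function of $y_1+ix_2$. Hence $x_1=W_1$ and $y_2=-W_2$ for a harmonic function $W(y_1,x_2)$, and $W_{11}\ge1$. By Proposition \ref{legendre}, \eqref{finger} defines $y=\nabla P^\lambda(x)$ for an analytic function $P^\lambda$ with positive Hessian of determinant one. If $d=3$ we add $x_3^2/2$ to $P^\lambda$.

On $\overline\Omega$ we have
\[
|y_1-x_1|\le\pi\lambda/2,\qquad -\delta\le y_2-x_2\le C\lambda,
\]
with $C$ depending only on $\Omega$. So $|\nabla P^\lambda-x|\le\eps$ for small $\lambda$. Moreover $\nabla P^\lambda(0)=\delta\n_0$. As $\lambda\to0$, we have $\nabla P^\lambda\to x$ locally uniformly away from the compact set
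\[
Z=\overline\Omega\cap\{x_1=x_2=0\}\subset\partial\Omega.
\]
In particular $E(P^\lambda)\to0$.

We claim that, if $\lambda$ is small, the conclusion holds for every smooth state $P_0$ with $|\nabla P_0-\nabla P^\lambda|\le\lambda$. Otherwise we find $\lambda_j\to0$, corresponding weak solutions $P^j$, and times $t_j\to t\in[\tau,T]$ with $\HH^1(\Sigma(P^j_{t_j}))=0$. After passing to a subsequence, $\Lambda_0^j\to K_0$, where
\begin{equation}\label{limit}
\delta\n_0\in K_0\subset\overline\Omega\cup\{z+s\n_0:\ z\in Z,\ 0\le s\le\delta\}.
\end{equation}
By Proposition \ref{passive}, the functions $P^j_{t_j}$ satisfy \eqref{close} and $\Lambda^j_{t_j}\to\Phi_t(K_0)$.

Follow the tip $\delta\n_0$. Up to time $T$, its projection stays within distance $\delta T$ of the origin. By the choice of $\delta$, its first coordinate is therefore strictly increasing. Write $\Phi_t(\delta\n_0)=\bar x+\delta\n(\bar x)$. If $\bar x$ were in $Z$, then $\{x_2=0\}$ would support $\Omega$ at $\bar x$. We would get $\n(\bar x)=\n_0$, and the first coordinate of the tip would be zero. Hence $\bar x\notin Z$.

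Finally, suppose that $\bar x+s\n(\bar x)\in\Phi_t(K_0)$ for some $s>0$. By \eqref{limit}, this point equals $\Phi_t(z+s\n_0)$ with $z\in Z$, and so $|\bar x-z|\le sT$. This is impossible for small $s$. Lemma \ref{shadow} applies with $s_1=\delta$ and gives a contradiction.
\end{proof}

\subsection{Examples}

In both examples $\Omega$ is the unit disk. The first shows that each hypothesis of Theorem \ref{criterion} is needed. The second shows that convexity of the initial target gives no protection against fronts.

\begin{example}\label{ex1}
Every radial smooth state $P(r)$ is a steady solution of \eqref{SG}, with $u=(1-r/P'(r))Jx$. If $P'(r)=r$ except in a thin layer near $r=1$, the energy can be arbitrarily small while the wind speed on the wall equals one. What fails in \eqref{wind} is that this speed is constant along the wall.

Next let $P_t=\frac12\langle A_tx,x\rangle$ and $u=\omega Jx$, where $A_0>0$ and $\omega=1-2/\tr A_0$. Then \eqref{SG} holds provided
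\[
\dot A=\tfrac{1+\omega}{2}(JA-AJ),
\]
so $A_t$ rotates rigidly and the solution is smooth for all time (compare \cite{MO}). If $A_0=\mathrm{diag}(2,1)$, then \eqref{wind} holds with $a=1/2$, $b=M=1$ and a short arc $I$ about $(0,1)$. Here it is the energy that is too large.
\end{example}

\begin{example}\label{ex2}
Let $\Lambda$ be the closed disk of radius $3$ centered at $(1,0)$. Let $\rho_0^j$ be smooth positive densities on $\Lambda$, of mass $\pi$, converging weakly to $1_\Omega$. The Brenier potential between smooth positive densities on smooth uniformly convex domains is smooth up to the boundary \cite{Caf,Urb}. So the potentials $P_0^j$ are smooth states, and $E(P^j_0)\to0$.

By \eqref{close}, if $y=\nabla P^j_0(x)$, then $x=\Pi(y)+o(1)$. Hence, for large $j$, \eqref{wind} holds with $a=3/2$, $b=5/2$, $M=4$ and a short arc $I$ about $(-1,0)$. Theorem \ref{criterion} shows that these data develop fronts.
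\end{example}

\section{The warm streak}\label{sec:slab}

The fronts of Section \ref{sec:wall} are created by a vertical or sloping wall. In meteorology the more familiar setting is the slab
\[
S=\TT^2\times(0,1),\qquad \TT=\RR/2\pi\mathbb{Z}.
\]
With constant potential vorticity and constant temperature on the lid, \eqref{SG} on $S$ is known as the surface semigeostrophic system \cite{LW}. Since $J\n=0$ on $\partial S$, the argument above gives nothing. However, the squareman of \cite[\S3]{CJLPR} shows that a notch in the target can tear the optimal map without any overhang. We will let the flow produce a long, narrow notch.

Write $x'=(x_1,x_2)$. On $S$, a potential $P$ is a convex function on $\RR^2\times[0,1]$ such that $P-|x'|^2/2$ is periodic, and the measures $\rho_t$ live on $\TT^2\times\RR$. Brenier potentials of this kind exist by \cite{McC}. With these conventions, the definitions and Properties \textbf{A} and \textbf{B} of Section \ref{sec:wall} carry over unchanged.

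\begin{theorem}\label{slab}
For every $\tau>0$ there are a time $t_0\in(0,\tau)$ and a smooth state $P_0$ on $S$, with $\det\nabla^2P_0\equiv1$ and $\partial_3P_0$ constant on $\{x_3=1\}$, such that every weak solution with datum $P_0$ satisfies $\HH^2(\Sigma(P_{t_0}))>0$. In particular, there is no classical solution on $[0,t_0]$.
\end{theorem}

We need one more tool, which holds both on $S$ and on bounded domains. It is the superposition principle \cite[Theorem 8.2.1]{AGS}, applied to \eqref{dual}.

\medskip
\noindent Property \textbf{C}: For every weak solution there is a finite measure $\eta$ on Lipschitz paths $Y$ such that $Y(t)$ has law $\rho_t$ for every $t$, and $\eta$-almost every path solves
\[
\dot Y=J(Y-X),\qquad X(t)=\nabla P_t^*(Y(t)),
\]
for almost every $t$.

\medskip
We call these paths \emph{particles}. For every $t$, the law of $X(t)$ is Lebesgue measure on the fluid domain. On $S$ we lift the particles to $\RR^3$ and understand all laws modulo periods.

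\subsection{Construction of the example}

We start from a steady jet, written in the geostrophic coordinates $(y',x_3)$ of Hoskins \cite{Hos}; its sinusoidal profile is of the kind used in \cite{HB}. Let $k\ge2$ and $q=1-k^{-2}$, and put
\[
\bar W(y',x_3)=\frac{|y'|^2-x_3^2}{2}+q\cos y_1\,\frac{\cosh(1-x_3)}{\cosh1}+qx_3\tanh1.
\]
Set $\alpha=\bar W_{11}=-\bar W_{33}$ and $\beta=\bar W_{13}$. Then $(1-\alpha)^2+\beta^2\le q^2$, so
\begin{equation}\label{ab}
k^{-2}\le\alpha\le2,\qquad\alpha^2+\beta^2\le2\alpha.
\end{equation}
At the origin, $\alpha=k^{-2}$ and $\beta=0$.

Proposition \ref{legendre} turns $\bar W$ into a smooth state $\bar P$ with $\det\nabla^2\bar P=1$. Its target is
\[
\bar\Lambda=\{\theta(y_1)\le y_3\le1-q\tanh1\},\qquad\theta(y_1)=q(\cos y_1-1)\tanh1\le0.
\]
Along the graph of $\nabla\bar P$ we have $x_2=y_2$ and $dx_1=\alpha\,dy_1+\beta\,dx_3$, and the Hessian of $\bar P$ is the quadratic form $\alpha(dy_1^2+dx_3^2)+dx_2^2$. By \eqref{ab}, the term $\alpha(dy_1^2+dx_3^2)$ dominates both $dx_1^2/2$ and $k^{-2}dx_3^2$. Therefore
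\begin{equation}\label{hess}
\nabla^2\bar P\ge\tfrac14\mathrm{diag}(1,1,k^{-2}),\qquad\nabla\bar P(0)=0,\qquad\nabla^2\bar P(0)=\mathrm{diag}(k^2,1,k^{-2}).
\end{equation}
The wind $J(y-\nabla\bar P^*(y))$ points in the $y_2$ direction and does not depend on $y_2$. So its flow preserves Lebesgue measure on $\bar\Lambda$.

For $\eps>0$ we introduce the magnified variables
\[
\hat y=\eps^{-1}(k^{-1}y_1,\ y_2,\ ky_3),\qquad\hat x=\eps^{-1}(kx_1,\ x_2,\ k^{-1}x_3).
\]
Since $\langle\hat x,\hat y\rangle=\eps^{-2}\langle x,y\rangle$, Property \textbf{A} holds in these variables. For fixed $k$, \eqref{hess} shows that $\eps^{-2}(\bar P-\bar P(0))\to|\hat x|^2/2$ in $C^2$ on bounded sets as $\eps\to0$.

We now warm a small spot on the ground. Fix $G\in C_c^\infty((-2,2)^2)$ such that $g=\partial_2G$ equals $1$ on $[-1,1]^2$. By Proposition \ref{data}, there is an absolute constant $\delta\in(0,1)$ with the following property. For every $k$ and all small $\eps$, there is a smooth state $P_0$ with $\det\nabla^2P_0=1$ and target
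\begin{equation}\label{target}
\Lambda_0=\big\{\theta(y_1)+\delta\eps k^{-1}g(\hat y')\le y_3\le1-q\tanh1\big\},
\end{equation}
and $\partial_3P_0$ is constant on the lid.

\begin{proof}[Proof of Theorem \ref{slab}]
We will choose a large even integer $N$, then $k$ large in terms of $N$ and $\tau$, and finally $\eps$ small in terms of $k$. We set $t_0=N/k<\min(1,\tau)$. Constants $C,C_0,C_1$ are independent of $N$, $k$ and $\eps$. Fix a weak solution with datum $P_0$. There are four steps.

\medskip
\noindent\emph{Step 1:} The solution stays close to the jet in the mean.

\noindent\emph{Step 2:} Near the spot, its velocity is pointwise close to that of the jet.

\noindent\emph{Step 3:} At time $t_0$, the target misses a vertical sheet of length comparable to $N$.

\noindent\emph{Step 4:} Part of this sheet is mapped by $\partial P^*_{t_0}$ into the interior of $S$.

\medskip
\noindent\emph{Step 1: Closeness in the mean.}
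This is a weak--strong stability estimate in the spirit of \cite{Loe,FT}. The point is that it is uniform in $k$.

Since $g=\partial_2G$, the slices of $\Lambda_0$ and $\bar\Lambda$ by each plane $\{y_1=\mathrm{const}\}$ have equal area. We couple Lebesgue measure on the two sets by leaving their intersection fixed and moving the rest within these slices. Gluing this coupling to $\eta$, we attach to each particle a reference point $\bar Y(0)\in\bar\Lambda$. Let $\bar Y(t)$ be its trajectory under the wind of the jet, and let $\bar X=\nabla\bar P^*(\bar Y)$. For every $t$, the laws of $\bar Y$ and $\bar X$ are Lebesgue measure on $\bar\Lambda$ and on $S$. Put
\[
D=Y-\bar Y,\qquad Z=X-\bar X,\qquad R=\bar P(X)-\bar P(\bar X)-\langle\bar Y,Z\rangle,
\]
\[
\|D\|^2=\int(D_1^2+D_2^2+k^2D_3^2)\,d\eta,\qquad\|Z\|_*^2=\int(Z_1^2+Z_2^2+k^{-2}Z_3^2)\,d\eta.
\]
At time zero, $D_1=0$ and $|D_2|+k|D_3|\le C\eps$, and $D$ vanishes outside a set of mass $C\eps^3$. Hence $\|D(0)\|^2\le C\eps^5$.

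By convexity, $P_t(\bar X)-P_t(X)+\langle Y,Z\rangle\ge0$. Adding this to $R$ gives
\[
R\le(\bar P-P_t)(X)-(\bar P-P_t)(\bar X)+\langle D,Z\rangle.
\]
The function $\bar P-P_t$ is periodic, and $X$ and $\bar X$ have the same law. So, by \eqref{hess},
\[
\tfrac18\|Z\|_*^2\le\int R\,d\eta\le\|D\|\,\|Z\|_*.
\]
Thus $\|Z\|_*\le8\|D\|$ and $\int R\,d\eta\le8\|D\|^2$. Since $\dot D=J(D-Z)$, Gronwall's inequality gives $\|D(t)\|\le e^{9t}\|D(0)\|$.

Define the \emph{defect} of a particle to be
\[
\mathfrak d=\eps^{-2}(D_1^2+D_2^2+k^2D_3^2+4R),
\]
and let $m=\eps^{-3}\eta$. We have shown that
\begin{equation}\label{defect}
\int\mathfrak d\,dm\le C_0\qquad\text{for all }t\in[0,t_0].
\end{equation}

From now on we work in the magnified variables and drop the hats. In particular, $P_t^*$ stands for $\eps^{-2}P^*_t$ as a function of $\hat y$. We stay in a bounded region, of size depending only on $N$. For small $\eps$, the part of this region in $\{y_3\ge0\}$ lies in $\bar\Lambda$, and there the law of $\bar Y$ under $m$ is Lebesgue measure.

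For a particle whose reference point is in this region, $\bar X=\bar Y+o(1)$, and
\[
\mathfrak d\ge|Y-\bar Y|^2+\min\{|X-\bar X|^2,1\}.
\]
The last term comes from the $C^2$ convergence of $\bar P$ and the fact that $R$ increases along rays from $\bar X$. Consequently, for fixed $0<r\le1$ and small $\eps$,
\begin{equation}\label{test}
\mathfrak d<r^2\quad\Longrightarrow\quad|Y-\bar Y|<2r\ \text{ and }\ |X-\bar Y|<2r.
\end{equation}

\medskip
\noindent\emph{Step 2: Pointwise closeness.}
We claim that, for $t\in[0,t_0]$,
\begin{equation}\label{point}
|x'-y'|\le C_1\qquad\text{whenever }|y'|\le2N,\quad0\le y_3\le1,\quad x\in\partial P_t^*(y).
\end{equation}
We use monotonicity to pass from $L^2$ to $L^\infty$, as in \cite{GO}. Fix $\ell\ge1$ such that a ball of radius $\ell$ has volume greater than $C_0$. Let $e$ be the horizontal unit vector in the direction of $x'-y'$, and let $p=y+6\ell(e+e_3)$. By \eqref{defect}, some particle with $\bar Y\in B_\ell(p)$ has defect less than $1$. By \eqref{test}, both $X$ and $Y$ then lie in $B_{3\ell}(p)$. So $v=Y-y$ satisfies
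\[
\langle v,e\rangle\ge3\ell,\qquad v_3>0,\qquad|v|\le12\ell,
\]
and also $|X-y|\le12\ell$. Since $x_3-y_3\ge-1$, Property \textbf{A} gives
\[
3\ell|x'-y'|-12\ell\le\langle x-y,v\rangle\le\langle X-y,v\rangle\le144\ell^2.
\]
This proves \eqref{point}.

\medskip
\noindent\emph{Step 3: The streak.}
We claim that $\Lambda_{t_0}$ is disjoint from
\[
\Gamma=\{y:\ y_2=Ny_1,\ |y_1|\le3/4,\ \delta/4\le y_3\le3\delta/4\}.
\]
In the magnified variables, particles solve
\[
\dot Y_1=-k^{-1}(Y_2-X_2),\qquad\dot Y_2=kY_1-k^{-1}X_1,\qquad\dot Y_3=0.
\]
Suppose that $Y(t_0)$ is within distance $\delta/(8N)$ of $\Gamma$. Then at time $t_0$,
\[
|Y_1|\le7/8,\qquad|Y_2-NY_1|\le1/4,\qquad0<Y_3\le7\delta/8.
\]
Follow the particle backward. As long as $|Y_1|\le1$ and $|Y_2|\le N+1$, \eqref{point} gives $|\dot Y_1|+|\dot Y_2-kY_1|\le C/k$. Since $t_0=N/k$, it follows that
\[
|Y_1(t)-Y_1(t_0)|\le CN/k^2,\qquad|Y_2(t)-ktY_1(t_0)|\le1/4+CN^2/k^2.
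\]
If $k/N$ is large, these bounds persist down to $t=0$, and they give $|Y_1(0)|<1$ and $|Y_2(0)|<1$. But by \eqref{target}, the lower boundary of $\Lambda_0$ over $[-1,1]^2$ is at height $\delta-o(1)>7\delta/8$. So $Y(0)\notin\Lambda_0$. Such particles form a null set, which proves the claim.

\medskip
\noindent\emph{Step 4: The front.}
Let $r=\delta/200$, and choose $N$ so that $C_0/N<r^2|B_r|$. Consider the $N+1$ points $(i/N,\,i,\,\delta/2)\in\Gamma$, where $i$ is an integer with $|i|\le N/2$. The open balls of radius $\delta/2$ about them are disjoint and lie in $\{y_3>0\}$. By \eqref{defect} at time $t_0$, one of them, say $B_{\delta/2}(p)$, satisfies
\[
\int_{\{\bar Y\in B_{\delta/2}(p)\}}\mathfrak d\,dm<r^2|B_r|.
\]
Hence every ball of radius $r$ inside it contains the reference point of a particle with defect less than $r^2$.

Let $\Delta\subset\Gamma$ be the closed planar disk of radius $\delta/4$ centered at $p$. Take $y\in\Delta$ and $x\in\partial P_{t_0}^*(y)$, and let $e$ be the unit vector in the direction of $x-y$. By \eqref{test}, there is a particle with $X,Y\in B_{3r}(y+6re)$. Property \textbf{A} gives
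\[
3r|x-y|\le\langle x-y,Y-y\rangle\le\langle X-y,Y-y\rangle\le81r^2,
\]
that is,
\begin{equation}\label{inside}
|x-y|\le27r<\delta/7.
\end{equation}
In particular $0<x_3<\delta$, so $x$ is an interior point of the slab. By Step 3 and Property \textbf{B}, $x\in\Sigma(P_{t_0})$.

It remains to estimate the area. Take $\xi\in\Delta$ with $|\xi-p|<\delta/10$, and let $y$ minimize $P_{t_0}^*-\langle\xi,\cdot\rangle$ over $\Delta$. There is $x\in\partial P_{t_0}^*(y)$ with $\langle x-\xi,\tilde y-y\rangle\ge0$ for all $\tilde y\in\Delta$. Choosing $\tilde y=\xi$ gives $|\xi-y|\le|x-y|$. By \eqref{inside}, $y$ is then in the relative interior of $\Delta$, so $x-\xi$ is normal to $\Delta$. Thus the orthogonal projection of $\Sigma(P_{t_0})$ onto the plane of $\Delta$ contains a disk, and $\HH^2(\Sigma(P_{t_0}))>0$.
\end{proof}

\appendix

\section{}\label{sec:app}

\begin{prop}\label{passive}
Let $\Omega$ be bounded and convex, and let $P^j$ be weak solutions on $[0,T]$ with $E(P_0^j)\to0$ and $\Lambda_0^j\to K_0$. If $t_j\to t$ in $[0,T]$, then $Q_j=P^j_{t_j}$ satisfies \eqref{close}, and $\Lambda^j_{t_j}\to\Phi_t(K_0)$.
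\end{prop}

\begin{proof}
We first recall why every weak solution conserves energy. The quantity $2E(P_t)$ is the squared Wasserstein distance between Lebesgue measure on $\Omega$ and $\rho_t$. By Property \textbf{C}, it is Lipschitz in $t$, and
\[
2E(P_t)\le\int|Y(t)-X(s)|^2\,d\eta,
\]
with equality at $t=s$. For almost every $s$, the right-hand side is differentiable at $t=s$, with derivative $2\int\langle Y-X,J(Y-X)\rangle\,d\eta=0$. So $E(P_t)$ has zero derivative almost everywhere, and is constant.

Along particles, $\frac{d}{dt}|Y|\le|X|$. Hence the functions $P^j_t$ are Lipschitz, uniformly in $j$ and $t$. Normalize them so that $P^j_t-|x|^2/2$ has mean zero. Conservation of energy and the Arzel\`a--Ascoli theorem give
\[
\omega_j:=\sup_{t\in[0,T]}\max_{\overline\Omega}\big|P^j_t-|x|^2/2\big|\longrightarrow0.
\]
Let $V=(|x|^2/2)^*$. Then $\nabla V=\Pi$ is $1$-Lipschitz, and $|(P_t^j)^*-V|\le\omega_j$ on $\RR^d$. If $x\in\partial(P^j_t)^*(y)$ and $h=x-\Pi(y)$, then
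\[
\langle x,h\rangle\le V(y+h)-V(y)+2\omega_j\le\langle\Pi(y),h\rangle+\tfrac12|h|^2+2\omega_j.
\]
So $|h|\le2\sqrt{\omega_j}$, which proves \eqref{close} uniformly in time.

It follows that almost every particle satisfies $|\dot Y-U(Y)|\le2\sqrt{\omega_j}$. By Gronwall's inequality, $|Y(t)-\Phi_t(Y(0))|\le2e^T\sqrt{\omega_j}$. The Hausdorff distance between $\Lambda_t^j$ and $\Phi_t(\Lambda_0^j)$ obeys the same bound, and the second assertion follows.
\end{proof}

The next statement is the classical partial Legendre transform. Primes denote the variables in $\RR^{n-1}$ and derivatives with respect to them.

\begin{prop}\label{legendre}
Let $W(y',z)$ be smooth for $y'\in\RR^{n-1}$ and $z$ in an interval. Assume that $\nabla'^2W\ge c>0$ and $\det\nabla'^2W+W_{zz}=0$. Then
\[
P(x',z)=\max_{y'}\big(\langle x',y'\rangle-W(y',z)\big)
\]
is smooth, and is analytic if $W$ is. It satisfies $\nabla^2P>0$, $\det\nabla^2P=1$, and
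\[
\nabla P(\nabla'W,z)=(y',-W_z).
\]
\end{prop}

\begin{proof}
The map $(y',z)\mapsto x=(\nabla'W,z)$ is a diffeomorphism. Differentiating $P=\langle x',y'\rangle-W$ gives the formula for $y=\nabla P$. The Jacobians of $x$ and $y$ with respect to $(y',z)$ are $\det\nabla'^2W$ and $-W_{zz}$, which are equal. Finally, the Hessian of $P$ is the quadratic form
\[
\langle dx,dy\rangle=\langle\nabla'^2W\,dy',dy'\rangle-W_{zz}\,dz^2,
\]
which is positive.
\end{proof}

\begin{prop}\label{data}
Let $\bar W$, $G$ and $g$ be as in Section \ref{sec:slab}. There is $\delta\in(0,1)$, independent of $k$, such that the following holds for every $k\ge2$ and all $\eps\le\eps(k)$. There is $w\in C^\infty(\TT^2\times[0,1])$ such that $W=\bar W+w$ satisfies the hypotheses of Proposition \ref{legendre}, and
\[
w_3=-\delta\eps k^{-1}g(\hat y')\ \text{ on }\{x_3=0\},\qquad w_3=0\ \text{ on }\{x_3=1\}.
\]
The corresponding smooth state has target \eqref{target}.
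\end{prop}

\begin{proof}
The last assertion holds because $-W_3$ is increasing in $x_3$. The equation for $w$ is
\[
\mathcal Lw:=w_{11}+\alpha w_{22}+w_{33}=-\det\nabla'^2w=\dv\mathcal N(w),
\]
where $\mathcal N(w)=(-w_1w_{22},\,w_1w_{12},\,0)$. The operator $\mathcal L$ is in divergence form, since $\alpha$ does not depend on $y_2$.

To encode the boundary data, fix $\chi\in C_c^\infty((-1,1))$ with $\chi(0)=1$, and set
\[
\psi=\delta\eps^2k^{-1}G(\hat y')\chi(\hat x_3),\qquad F^0=(0,\psi_3,-\psi_2).
\]
Then $\dv F^0=0$. For $w\in C^{2,1/2}$, let $\mathcal Tw\in C^{2,1/2}$ be the solution $v$, unique up to a constant, of the Neumann problem
\[
\mathcal Lv=\dv F\ \text{ in }S,\qquad v_3=F_3\ \text{ on }\partial S,\qquad F=F^0+\mathcal N(w).
\]
Here $F_i$ are the components of $F$, and the compatibility condition holds by the divergence theorem. We look for a fixed point of $\mathcal T$, in a norm chosen so that the constants do not depend on $k$.

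For $p\in\overline S$, set
\[
w^p(\xi)=\eps^{-2}w\big(p+\eps(\alpha(p)^{-1/2}\xi_1,\ \xi_2,\ \alpha(p)^{-1/2}\xi_3)\big),
\]
and let $B_r^p$ be the part of $\{|\xi|<r\}$ that corresponds to points of $\overline S$. On functions modulo constants, define
\[
\mathcal E(w)^2=\eps^{-5}\int_S(w_1^2+\alpha w_2^2+w_3^2),\qquad
[w]=\mathcal E(w)+\sup_p\|\nabla w^p\|_{C^{1,1/2}(B_1^p)}.
\]
For fixed $k$, the function $\alpha/\alpha(p)$ tends to $1$ in $C^2(B_3^p)$ as $\eps\to0$, uniformly in $p$. So, if $\eps\le\eps(k)$, then in the variable $\xi$:
\begin{itemize}
\item $\mathcal L/\alpha(p)$ is a small perturbation of the Laplacian;
\item $\det\nabla'^2w/\alpha(p)=\det\nabla'^2w^p$;
\item $\|\nabla w^p\|_{L^2(B_2^p)}\le2\mathcal E(w)$;
\item overlapping charts differ by affine maps whose linear parts are close to the identity.
\end{itemize}

Multiplying the equation by $v$ and integrating gives
\begin{equation}\label{energy}
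\mathcal E(v)^2\le\eps^{-5}\int_S(F_1^2+\alpha^{-1}F_2^2+F_3^2).
\end{equation}
The support of $F^0$ has volume at most $Ck^2\eps^3$. On it, $\alpha=k^{-2}(1+o(1))$, and the integrand for $F^0$ is at most $C\delta^2\eps^2k^{-2}$. The integrand for $\mathcal N(w)$ is
\[
w_1^2(w_{22}^2+\alpha^{-1}w_{12}^2)\le C[w]^2w_1^2.
\]
Hence $\mathcal E(v)\le C(\delta+[w]^2)$.

In each chart, the right-hand side of the equation for $v^p$ has $C^{1/2}(B_2^p)$ norm at most $C[w]^2$. Its Neumann datum has $C^{1,1/2}$ norm at most $C\delta$. The local Schauder estimates, in the interior and at a flat Neumann boundary \cite[Chapter 6]{GT}, bound $\|\nabla v^p\|_{C^{1,1/2}(B_1^p)}$ by these two quantities and $\|\nabla v^p\|_{L^2(B_2^p)}$. Since $\mathcal N$ is quadratic, the same reasoning applies to differences. We obtain
\[
[\mathcal Tw]\le C(\delta+[w]^2),\qquad[\mathcal Tw-\mathcal T\tilde w]\le C([w]+[\tilde w])\,[w-\tilde w],
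\]
with $C$ independent of $k$ and $\eps$.

For a small absolute $\delta$, the map $\mathcal T$ is therefore a contraction of $\{[w]\le2C\delta\}$. Let $w$ be its fixed point. At each $p$, the matrix $\nabla'^2W$ is congruent to $\mathrm{Id}+\nabla'^2w^p(0)$, which is positive if $\delta$ is small. Thus $W$ is a $C^{2,1/2}$ solution of a smooth elliptic equation with smooth Neumann data. Tangential difference quotients and the Schauder estimates show that it is smooth up to the boundary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACDF1} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli, \emph{Existence of Eulerian solutions to the semigeostrophic equations in physical space: the 2-dimensional periodic case}, Comm. Partial Differential Equations 37 (2012).

\bibitem{ACDF2} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli, \emph{A global existence result for the semigeostrophic equations in three dimensional convex domains}, Discrete Contin. Dyn. Syst. 34 (2014).

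\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{BB} J.-D. Benamou, Y. Brenier, \emph{Weak existence for the semigeostrophic equations formulated as a coupled Monge--Amp\`ere/transport problem}, SIAM J. Appl. Math. 58 (1998).

\bibitem{Caf} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. 144 (1996).

\bibitem{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu, X. Wu, \emph{Hausdorff dimension of the singular set in optimal transport}, arXiv:2610.28228.

\bibitem{CCF} J. Cheng, M. Cullen, M. Feldman, \emph{Classical solutions to semi-geostrophic system with variable Coriolis parameter}, Arch. Ration. Mech. Anal. 227 (2018).

\bibitem{CJLPR} O. Chodosh, V. Jain, M. Lindsey, L. Panchev, Y. A. Rubinstein, \emph{On discontinuity of planar optimal transport maps}, J. Topol. Anal. 7 (2015).

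\bibitem{CF} M. Cullen, M. Feldman, \emph{Lagrangian solutions of semigeostrophic equations in physical space}, SIAM J. Math. Anal. 37 (2006).

\bibitem{CP} M. Cullen, R. J. Purser, \emph{An extended Lagrangian theory of semi-geostrophic frontogenesis}, J. Atmos. Sci. 41 (1984).

\bibitem{DEJ} T. Drivas, T. Elgindi, I.-J. Jeong, \emph{Twisting in Hamiltonian flows and perfect fluids}, Invent. Math. 238 (2024).

\bibitem{FT} M. Feldman, A. Tudorascu, \emph{The semi-geostrophic system: weak-strong uniqueness under uniform convexity}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{Fig} A. Figalli, \emph{Global existence for the semigeostrophic equations via Sobolev estimates for Monge--Amp\`ere}, in: Partial differential equations and geometric measure theory, Lecture Notes in Math. 2211, Springer, 2018.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

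\bibitem{GO} M. Goldman, F. Otto, \emph{A variational proof of partial regularity for optimal transportation maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{Hos} B. J. Hoskins, \emph{The geostrophic momentum approximation and the semi-geostrophic equations}, J. Atmos. Sci. 32 (1975).

\bibitem{HB} B. J. Hoskins, F. P. Bretherton, \emph{Atmospheric frontogenesis models: mathematical formulation and solution}, J. Atmos. Sci. 29 (1972).

\bibitem{LW} S. Lisai, M. Wilkinson, \emph{Smooth solutions of the surface semi-geostrophic equations}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{Loe} G. Loeper, \emph{A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system}, SIAM J. Math. Anal. 38 (2006).

\bibitem{McC} R. J. McCann, \emph{Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. 11 (2001).

\bibitem{MO} R. J. McCann, A. Oberman, \emph{Exact semi-geostrophic flows in an elliptical ocean basin}, Nonlinearity 17 (2004).

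\bibitem{MR} R. J. McCann, A. Rakshit, \emph{Discontinuities in optimal transport between nonconvex domains}, arXiv:2611.03950.

\bibitem{Nad} N. Nadirashvili, \emph{Wandering solutions of the two-dimensional Euler equation}, Funct. Anal. Appl. 25 (1991).

\bibitem{Sil} L. Silini, \emph{Local existence of smooth solutions for the semigeostrophic equations on curved domains}, preprint, 2022.

\bibitem{Urb} J. Urbas, \emph{On the second boundary value problem for equations of Monge--Amp\`ere type}, J. Reine Angew. Math. 487 (1997).

\end{thebibliography}

\end{document}
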